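\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\eps{\varepsilon}
\def\th{\vartheta}
\def\ph{\varphi}
\def\cE{\mathcal E}
\def\av#1{\big\langle #1\big\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title[Almost conservation of energy]
{Almost conservation of energy for the spatially inhomogeneous
Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Boltzmann equation on the torus with cutoff hard
potentials, in any dimension. Every initial datum of finite mass,
energy and entropy is shown to have a global DiPerna--Lions solution
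whose loss of kinetic energy, integrated over all times, is as small
as we please. The same holds for the defect in the local conservation
of momentum. The proof rests on a comparison principle with a
power-law barrier, which brings lost energy back from infinite
velocities through an arbitrary gas. It follows that uniqueness
implies exact conservation. Exact conservation for general data is
not obtained.
\end{abstract}

\maketitle

\section{Introduction and main result}

A dilute gas in the periodic box $\T^d=\R^d/\mathbb Z^d$, $d\ge2$, is
described by a density $f(x,v,t)\ge0$ which solves the Boltzmann
equation
\begin{equation}\label{eq:boltz}
(\partial_t+v\cdot\nabla_x)f=Q(f),\qquad f|_{t=0}=f_0 .
\end{equation}
The collision operator $Q$ is recalled below; see also \cite{CIP,Vi}.
Collisions are elastic, so the kinetic energy
\[
E(f)=\int_{\T^d}\int_{\R^d} f\,|v|^2\,dv\,dx
\]
ought to be constant in time. For general large data, however, the only
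global solutions available are those of DiPerna and Lions \cite{DL1},
and they are only known to satisfy $E(f(t))\le E(f_0)$. Whether there
is always a solution for which equality holds has been open since
their work, cf.~\cite{Vi}. We prove that equality can be achieved up
to an arbitrarily small error.

\begin{theorem}\label{thm:1}
Consider~\eqref{eq:boltz} for hard spheres, or for any cutoff hard
potential~\eqref{eq:B}. Let $f_0\ge0$ have finite mass, energy and
entropy, and let $\eps>0$. Then there is a global DiPerna--Lions
solution $f$, in the sense of Definition~\ref{def:sol}, such that
\[
E(f(t))\le E(f_0)\quad\text{for all }t\ge0,\qquad
\int_0^\infty\big(E(f_0)-E(f(t))\big)\,dt\le\eps .
\]
This solution satisfies the local conservation of momentum up to a
defect measure whose trace has total mass at most $\eps$ on
$\T^d\times(0,\infty)$.
\end{theorem}

Let us explain how this relates to the study of high-velocity tails.
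For spatially homogeneous solutions these tails are well understood.
Gaussian moments propagate \cite{Bo}, and Gamba, Panferov and Villani
\cite{GPV} proved that pointwise Maxwellian upper bounds do so as
well, uniformly in time. They extended their result to inhomogeneous
solutions which satisfy certain a priori bounds at every point of
space. Unconditional pointwise bounds were obtained recently by Zhu
\cite{Zh} for hard spheres in one space dimension, a setting in which
conservation of energy had been studied by Cercignani \cite{Ce}. In
three dimensions, Jiang, Shao, Wei, Zhang and Zhou \cite{JSWZZ} showed
that for very hard potentials the density of a smooth solution can
blow up in finite time.

In several space dimensions even the weakest statement about the tails
is missing, namely that no energy escapes to $|v|=\infty$. To our
knowledge, nothing so far excluded a datum all of whose solutions lose
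a fixed fraction of their energy for good. Theorem~\ref{thm:1}
excludes this.

The theorem falls short of exact conservation. The energy is only lower
semicontinuous under the convergence of solutions, so we cannot let
$\eps\to0$. The theorem gives no pointwise bounds either. Finally, it
concerns some solutions rather than all of them, and we do not claim
that their energy is monotone: when energy is lost, our construction
gives it back.

Two earlier ideas are behind this construction. Wennberg \cite{We} and
Lu and Wennberg \cite{LW} discovered that, for hard potentials,
solutions of the \emph{homogeneous} equation can gain energy from
infinite velocities. For the compressible Euler equations, restarting a
generalized solution with its energy defect turned into heat is a
known device, see \cite{FJL}. There the temperature is simply allowed
to jump, whereas a solution of~\eqref{eq:boltz} must stay continuous in
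$L^1$. The arguments of \cite{We,LW} use the moment estimates of the
homogeneous theory, which are not available here. The difficulty is to
show that energy supplied at infinity does reach finite velocities in
a gas of which we know only the total mass, energy and entropy.

We now make the statement precise. The collision operator is
\[
Q(f)=\int_{\R^d}\int_{S^{d-1}}(f'f'_*-ff_*)\,B(v-v_*,\sigma)\,
d\sigma\,dv_*=Q^+(f)-Q^-(f),
\]
where $f_*$, $f'$, $f'_*$ are the values of $f$ at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\,\sigma,\qquad
v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\,\sigma .
\]
With $\cos\th=\sigma\cdot(v-v_*)/|v-v_*|$, we assume that
\begin{equation}\label{eq:B}
B=|v-v_*|^\beta\,b(\cos\th),\qquad 0<\beta<2,\qquad b\ge0,\qquad
\int_{S^{d-1}}b\,d\sigma=1 .
\end{equation}
This includes hard spheres ($\beta=1$) and all the kernels of
\cite{GPV}. We write $\langle\,\cdot\,\rangle$ for the average with
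respect to $b(\cos\th)\,d\sigma$. By the usual symmetries,
\begin{equation}\label{eq:weak}
\int Q^+(f)\,\ph\,dv=\iint_{|v_*|<|v|}ff_*\,|v-v_*|^\beta\,
\av{\ph(v')+\ph(v'_*)}\,dv_*\,dv .
\end{equation}
We shall also use the identities
\begin{equation}\label{eq:kin}
|v'-v_*|=|v-v_*|\cos\tfrac\th2,\qquad
|v'_*-v_*|=|v-v_*|\sin\tfrac\th2 .
\end{equation}

A function $g\ge0$ is called \emph{admissible} if
$0<\iint g\,(1+|v|^2+|\log g|)\,dv\,dx<\infty$. (For $f_0=0$ there is
nothing to prove.) We set $\rho=\int f\,dv$ and
\[
H(f)=\iint f\log f,\qquad
D(f)=\frac14\iiiint B\,(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}.
\]

\begin{definition}\label{def:sol}
Let $f_0$ be admissible, $\cE\ge E(f_0)$, and $I=[0,T]$ or $[0,T)$. A
\emph{solution of level $\cE$} on $I$ consists of a nonnegative
$f\in C(I;L^1(\T^d\times\R^d))$ with $f(0)=f_0$, and of a measurable
family $\mu_t$ of measures on $\T^d$ with values in the nonnegative
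symmetric matrices, with the following properties.

(a) The functions $Q^\pm(f)/(1+f)$ are locally integrable and, in the
sense of distributions,
\[
(\partial_t+v\cdot\nabla_x)\log(1+f)=\frac{Q(f)}{1+f}.
\]

(b) For every $t\in I$ we have $E(f(t))\le\cE$ and
$H(f(t))+\int_0^tD(f)\,ds\le H(f_0)$.

(c) In the sense of distributions,
\[
\partial_t\rho+\dv_x\!\int fv\,dv=0,\qquad
\partial_t\!\int fv\,dv+\dv_x\Big(\int f\,v\otimes v\,dv+\mu\Big)=0,
\]
and $E(f(t))+\int_{\T^d}\tr\mu_t=\cE$ for a.\,a. $t$.

A \emph{DiPerna--Lions solution} is a solution of level $E(f_0)$.
\end{definition}

Such solutions are obtained as limits of truncated problems. Let
$\Phi_n$ be bounded continuous functions with
\begin{equation}\label{eq:Phi0}
0\le\Phi_n(r)\le r^\beta,\qquad \Phi_n(r)=r^\beta\quad\text{for }r\le n,
\end{equation}
let $Q_n$ be the collision operator with kernel
$\Phi_n(|v-v_*|)\,b(\cos\th)$, and consider
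\begin{equation}\label{eq:trunc}
(\partial_t+v\cdot\nabla_x)f_n=\frac{Q_n(f_n)}{1+\rho_n/n},\qquad
\rho_n=\int f_n\,dv,\qquad f_n|_{t=0}=g_n .
\end{equation}
The next theorem collects what we need from the existing theory.

\begin{theorem}\label{known}
Let $g_n$ and $g$ be admissible, and suppose that $g_n\to g$ in $L^1$,
$H(g_n)\to H(g)$ and $E(g_n)\to\cE<\infty$.

{\rm(i)} Problem~\eqref{eq:trunc} has a unique solution
$f_n\in C([0,\infty);L^1)$. It is nonnegative, conserves mass and
energy, and satisfies $H(f_n(t))\le H(g_n)$.

{\rm(ii)} Along a subsequence, for every $T<\infty$, we have
$f_n\rightharpoonup f$ weakly in $L^1(\T^d\times\R^d\times(0,T))$ and
$\rho_n\to\rho$ strongly in $L^1(\T^d\times(0,T))$. The limit $f$ is a
solution of level $\cE$ on $[0,\infty)$ with initial datum $g$.
\end{theorem}

This is the compactness theorem by which DiPerna and Lions construct
their solutions \cite{DL1}; see also \cite[Ch.~5]{CIP}. The entropy
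inequality is proved in \cite{DL2}, and the formulation (c) is due to
Lions and Masmoudi \cite{LM}. These proofs use only a uniform bound on
$E(g_n)$, so $\cE$ may be larger than $E(g)$. In the references the
kernels and the data are also smoothed. This makes no difference,
since for fixed $n$ the solution of~\eqref{eq:trunc} depends
continuously on both in $C([0,T];L^1)$.

Our main contribution is the following local statement. It says that
any missing amount of energy can be restored, almost entirely and in a
very short time, starting from any state.

\begin{theorem}\label{local}
Let $g$ be admissible, $\cE\ge E(g)$ and $\eta>0$. Then there are
$\tau\in(0,1]$ and a solution of level $\cE$ on $[0,\tau]$, with
initial datum $g$, such that
\[
\frac1\tau\int_0^\tau E(f(t))\,dt\ \ge\ \cE-\eta .
\]
\end{theorem}

We shall deduce Theorem~\ref{thm:1} from it, together with the
following consequences.

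\begin{corollary}\label{cor}
Let $f_0$ be admissible.

{\rm(i)} If $f_0$ has only finitely many global DiPerna--Lions
solutions, in particular if it has only one, then one of them conserves
energy for a.\,a. $t$ and satisfies the local conservation of momentum
with no defect.

{\rm(ii)} For every $\cE\ge E(f_0)$ there is a global solution of level
$\cE$ with $\int_0^\infty(\cE-E(f(t)))\,dt<\infty$. Hence, if the
inequality $E(f(t))\le E(f_0)$ is not imposed, every admissible datum
has a continuum of renormalized solutions satisfying the entropy
inequality.
\end{corollary}

\begin{remark}
For the homogeneous equation conservation of energy implies uniqueness
\cite{MW}. According to the recent preprint \cite{OA}, this implication
fails for~\eqref{eq:boltz}. Part (i) shows that the converse
implication holds. Part (ii) is an inhomogeneous counterpart of the
examples in \cite{We,LW}.
\end{remark}

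The paper is organized as follows. In Section~\ref{sec:cp} we choose
the truncation so that the missing energy is stored at very large
velocities and released at a controlled rate. We then construct a
function $k$ which lies below both $f_n$ and an explicit barrier
independent of $x$ and $t$. Section~\ref{sec:L1} shows that $k$ keeps
its energy and carries it down to finite velocities. The theorems are
proved in Section~\ref{sec:con}. Three Appendices contain auxiliary
facts.

\medskip\noindent
{\bf Convention:} In Sections~\ref{sec:cp} and~\ref{sec:L1} the datum
$g$ and the level $\cE$ are fixed, and
\[
m=\iint g,\qquad \delta=\cE-E(g)\ge0,\qquad \omega=|S^{d-1}| .
\]
The letter $C$ denotes constants that depend only on $d$, $\beta$, $b$,
$g$ and $\cE$.

\section{Comparison principle with a power-law barrier}\label{sec:cp}

We follow the approach of \cite{GPV} in regarding the solution as a
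given medium and comparing solutions of a \emph{linear} Boltzmann
equation in that medium. A fast particle sees the medium as being
almost at rest, and each collision shares its energy between two
particles. This branching process has a stationary state with constant
energy flux. Such power laws are familiar in physics
\cite{KKMN,BM}. What matters for us is that the stationary state does
not depend on the density of the medium.

\begin{lemma}\label{lem:flux}
For every $v_*\in\R^d$ and every measurable $\ph\ge0$,
\[
\int_{\R^d}\frac{\av{\ph(v')+\ph(v'_*)}}{|v-v_*|^{d+2}}\,dv
=\int_{\R^d}\frac{\ph(v)}{|v-v_*|^{d+2}}\,dv .
\]
\end{lemma}

\begin{proof}
By translation we may take $v_*=0$. Neither side changes when $\ph$ is
composed with a rotation, so after averaging over rotations we may
assume that $\ph$ is radial. For $c>0$ we have
$\int|v|^{-d-2}\ph(cv)\,dv=c^2\int|v|^{-d-2}\ph(v)\,dv$. By
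\eqref{eq:kin}, the left-hand side is therefore the right-hand side
multiplied by $\av{\cos^2\frac\th2+\sin^2\frac\th2}=1$.
\end{proof}

We now choose the truncation. Fix $\Lambda\ge2$, $R\ge1$ and
$\tau\in(0,1]$, and set
\[
\kappa=\frac\Lambda\tau,\qquad V=V_n=\frac{n^{1+\beta}}\kappa .
\]
We always take $n$ so large that $V\ge2n$ and $n>R$. Define
\begin{equation}\label{eq:Phi}
\Phi(r)=\Phi_n(r)=
\begin{cases}
r^\beta, & 0\le r\le n,\\
n^{1+\beta}/r, & n\le r\le V,\\
\kappa, & r\ge V .
\end{cases}
\end{equation}
Thus particles with speed of order $V$ collide at a rate of order
$\kappa$, however large $n$ is. The function $\Phi$
satisfies~\eqref{eq:Phi0}, it is bounded by $n^\beta$, and
$\Phi(r)\ge\kappa$ for $r\ge\kappa^{1/\beta}$. Its logarithmic slope
$r\Phi'/\Phi$ lies in $[-1,2]$, so
\begin{equation}\label{eq:slope}
\Phi(r)\le\Phi(s)\,\max\Big\{\frac{r^2}{s^2},\,\frac sr\Big\},
\qquad r,s>0 .
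\end{equation}

The barrier and the initial reservoir of energy are
\begin{equation}\label{eq:P}
P(v)=\frac{j}{|v|^{d+2}\,\Phi(|v|)},\qquad
k_0=P\,1_{\{V/2\le|v|\le V\}},\qquad
\text{where }\ j=\frac{2\delta\kappa}{\omega}.
\end{equation}
On its support, $k_0=2\delta\,\omega^{-1}V^{-1}|v|^{-d-1}$. Consequently
\begin{equation}\label{eq:k0}
E(k_0)=\delta,\qquad \iint k_0\le\frac{4\delta}{V^2},\qquad
\iint k_0\,|\log k_0|\to0\quad(n\to\infty).
\end{equation}
Note also that $j\tau\le C\Lambda$.

Let $f_n$ solve~\eqref{eq:trunc} with $g_n=g+k_0$. Then $E(g_n)=\cE$
and $g_n\to g$ in $L^1$. Moreover $H(g_n)\to H(g)$. This follows
from~\eqref{eq:k0} and from the inequality
\[
0\le(y+z)\log(y+z)-y\log y-z\log z\le(y+z)\log2,\qquad y,z\ge0,
\]
which we need only on the set $|v|\ge V/2$. So Theorem~\ref{known}
applies, and we pass to the subsequence given there. For large $n$,
\begin{equation}\label{eq:apriori}
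\iint f_n(t)\,(1+|v|^2)\le C,\qquad
\int_{\{\rho_n(t)>K\}}\rho_n(t)\,dx\le\frac C{\log K}\quad(K\ge2),
\end{equation}
uniformly in $t$; for the second bound see Appendix~A. Put
\[
F=\frac{f_n}{1+\rho_n/n},\qquad
\nu(x,v,t)=\int F_*\,\Phi(|v-v_*|)\,dv_*\le n^{1+\beta}.
\]
Equation~\eqref{eq:trunc} then reads
\begin{equation}\label{eq:fn}
(\partial_t+v\cdot\nabla_x+\nu)f_n=\frac{Q_n^+(f_n)}{1+\rho_n/n}.
\end{equation}

The particles of the medium are not really at rest. To compensate for
their motion we keep only a fraction of each collision, given by the
weight
\[
\chi(v,v_*)=\Big(1-\frac{|v_*|}{|v|}\Big)_+^{\,q}\,1_{\{|v|>R\}},
\qquad q=d+4 .
\]
If $|v_*|<|v|$, then
$\big|\log(|v-v_*|/|v|)\big|\le-\log(1-|v_*|/|v|)$. The logarithmic
slopes of $P$ and $\Phi$ are at most $q$ in absolute value. Hence, with
$\chi=\chi(v,v_*)$,
\begin{equation}\label{eq:chi}
\chi\,P(v)\le P(v-v_*),\qquad \chi\,P(v-v_*)\le P(v),\qquad
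\chi\,\Phi(|v-v_*|)\le\Phi(|v|).
\end{equation}

For $k\ge0$ we define, at each $(x,t)$, the linear ``gain'' term
\[
G[k]=\iint F'_*\,k'\,\chi(v',v'_*)\,\chi(v,v'_*)\,\Phi(|v-v_*|)\,
\big(b(\cos\th)+b(-\cos\th)\big)\,d\sigma\,dv_* .
\]
Exchanging pre- and post-collisional variables gives its weak form
\begin{equation}\label{eq:Gweak}
\int G[k]\,\ph\,dv=\iint F_*\,k\,\Phi(|v-v_*|)\,\chi(v,v_*)\,
A_\ph(v,v_*)\,dv_*\,dv,
\end{equation}
where
\[
A_\ph(v,v_*)=\av{\chi(v',v_*)\,\ph(v')+\chi(v'_*,v_*)\,\ph(v'_*)} .
\]

\begin{lemma}\label{lem:barrier}
Almost everywhere,
\[
G[f_n]\le\frac{Q_n^+(f_n)}{1+\rho_n/n}\qquad\text{and}\qquad
G[P]\le\nu P .
\]
\end{lemma}

\begin{proof}
We test against $\ph\ge0$. Since $0\le\chi\le1$ and $\chi(v,v_*)=0$ for
$|v_*|\ge|v|$, the first inequality follows by comparing
\eqref{eq:Gweak} with the analogue of~\eqref{eq:weak} for $Q_n^+$.

For the second one, fix $v_*$. We use in turn the first inequality
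in~\eqref{eq:chi}, Lemma~\ref{lem:flux} applied to
$\chi(\cdot,v_*)\ph$, and the second inequality in~\eqref{eq:chi}:
\[
\begin{split}
\int P(v)\,\Phi(|v-v_*|)\,\chi(v,v_*)\,A_\ph\,dv
&\le j\int\frac{A_\ph(v,v_*)}{|v-v_*|^{d+2}}\,dv\\
&=\int P(v-v_*)\,\Phi(|v-v_*|)\,\chi(v,v_*)\,\ph(v)\,dv\\
&\le\int P(v)\,\Phi(|v-v_*|)\,\ph(v)\,dv .
\end{split}
\]
It remains to integrate against $F_*\,dv_*$.
\end{proof}

\begin{proposition}\label{prop:comp}
The linear problem
\begin{equation}\label{eq:k}
(\partial_t+v\cdot\nabla_x+\nu)\,k=G[k],\qquad k|_{t=0}=k_0,
\end{equation}
has a mild solution which vanishes for $|v|\le R$ and satisfies
\[
0\le k\le f_n,\qquad k\le P .
\]
For every $\ph=\ph(v)$ with $0\le\ph\le|v|^{5/2}$ on $\{|v|>R\}$, the
function $t\mapsto\iint k\ph$ is locally absolutely continuous, and
\begin{equation}\label{eq:mom}
\frac d{dt}\iint k\,\ph=\iiint F_*\,k\,\Phi(|v-v_*|)\,
\big(\chi(v,v_*)A_\ph(v,v_*)-\ph(v)\big)\,dv_*\,dv\,dx .
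\end{equation}
\end{proposition}

\begin{proof}
Set $k^0=0$, and define $k^{i+1}$ by integrating
\[
(\partial_t+v\cdot\nabla_x+\nu)\,k^{i+1}=G[k^i],\qquad
k^{i+1}|_{t=0}=k_0
\]
along characteristics. This operation and the map $G$ both preserve
order, so the sequence $k^i$ increases.

The barrier does not depend on $x$ or $t$, so
$(\partial_t+v\cdot\nabla_x+\nu)P=\nu P\ge G[P]$. By~\eqref{eq:fn} and
Lemma~\ref{lem:barrier}, $f_n$ is a supersolution too. Both functions
dominate $k_0$ initially, and by induction $k^i\le\min\{f_n,P\}$. The
monotone limit $k$ solves~\eqref{eq:k}. It vanishes for $|v|\le R$
because $k_0$ and $G[k]$ do.

When $\chi(v,v_*)\ne0$ we have $|v'|,|v'_*|\le\sqrt2\,|v|$. Hence
$\int G[k^i]\,|v|^{5/2}dv\le Cn^{1+\beta}\int k^i|v|^{5/2}dv$. By
iteration, $\iint k\,|v|^{5/2}$ is bounded on bounded time intervals,
for fixed $n$. Since $\nu$ is bounded, we may integrate~\eqref{eq:k}
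against $\ph$, which gives~\eqref{eq:mom}.
\end{proof}

The inequality $k\le P$ is the key to what follows. It bounds $k$
\emph{uniformly in $x$}, whatever concentrations $f_n$ may develop. The
error terms in~\eqref{eq:mom} will therefore be linear in $f_n$, and
\eqref{eq:apriori} will suffice to control them.

\section{Weighted $L^1$ estimates of the lower bound}\label{sec:L1}

We first show that $k$ loses little energy. There are three causes of
loss: the weight $\chi$, collisions with fast particles of the medium,
and the passage below the speed $R$.

\begin{lemma}\label{lem:keep}
For $0\le t\le\tau$, $K\ge2$ and $n$ large,
\[
E(k(t))\ \ge\ \delta-\frac{4\delta R^2}{V^2}
-C\Big(R^2K\tau+\frac\Lambda R+\frac\Lambda{\log K}\Big).
\]
\end{lemma}

\begin{proof}
We use~\eqref{eq:mom} with $\ph=(|v|^2-R^2)_+$. Only velocities with
$|v|>R$ contribute.

Suppose first that $|v_*|\le|v|/2$. Bernoulli's inequality gives
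$\chi(z,v_*)\ph(z)\ge\ph(z)-q|v_*||z|$ for every $z$. The conservation
of energy in a collision gives
\[
\ph(v')+\ph(v'_*)\ge\ph(v)-R^2,\qquad |v'|+|v'_*|\le2|v|,\qquad
A_\ph\le2|v|^2 .
\]
Thus $A_\ph\ge\ph(v)-R^2-2q|v_*||v|$. Since
$1-\chi(v,v_*)\le q|v_*|/|v|$, we obtain
\[
\chi(v,v_*)A_\ph-\ph(v)\ \ge\ -R^2-4q\,|v_*||v| .
\]
In this case we also have $\Phi(|v-v_*|)\le3\,\Phi(|v|)$,
by~\eqref{eq:slope}. If instead $|v_*|>|v|/2$, we simply use
$\chi A_\ph-\ph\ge-|v|^2$.

Since $F\le f_n$ and $k\le P$, it follows that
$\frac d{dt}\iint k\ph\ge-I_1-I_2-I_3$, where
\[
\begin{split}
I_1&=3R^2\iint\rho_n\,\Phi(|v|)\,k\,dv\,dx,\\
I_2&=12\,q\,j\iint f_n(v_*)\,|v_*|\int_{|v|>R}|v|^{-d-1}\,dv\,dv_*\,dx,\\
I_3&=j\iint f_n(v_*)\int_{R<|v|<2|v_*|}
\frac{\Phi(|v-v_*|)}{\Phi(|v|)}\,\frac{dv}{|v|^d}\,dv_*\,dx .
\end{split}
\]
By~\eqref{eq:apriori}, $I_2\le Cj/R$. In $I_3$, the
inequality~\eqref{eq:slope} bounds the quotient by
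\[
\frac{9|v_*|^2}{|v|^2}+\frac{|v|}{|v-v_*|}.
\]
The first term contributes at most $C|v_*|^2/R^2$ to the inner
integral. The second contributes at most
\[
\int_{|v|<2|v_*|}\frac{dv}{|v|^{d-1}\,|v-v_*|}.
\]
This is a finite constant independent of $v_*$, by homogeneity and
because $d\ge2$. It is present only when $2|v_*|>R$, so it may be
replaced by $C|v_*|/R$. Hence $I_3\le Cj/R$.

In $I_1$ we split the torus. Where $\rho_n\le K$ we use
$\Phi(|v|)\le|v|^2$, which holds since $|v|>R\ge1$, together with
$k\le f_n$. Where $\rho_n>K$ we use
\[
\int\Phi(|v|)\,k\,dv\le j\int_{|v|>R}|v|^{-d-2}\,dv=\frac{j\omega}{2R^2}.
\]
With~\eqref{eq:apriori} this gives $I_1\le CR^2K+Cj/\log K$.

We integrate in time and recall that $j\tau\le C\Lambda$. The lemma
follows, since $E(k)\ge\iint k\ph$ and, by~\eqref{eq:k0},
$\iint k_0\ph\ge\delta-4\delta R^2/V^2$.
\end{proof}

Next we show that the energy of $k$ does not stay at velocities that
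go to infinity with $n$.

\begin{lemma}\label{lem:down}
For every $R'\ge R$,
\[
\limsup_{n\to\infty}\ \frac1\tau\int_0^\tau\!\iint_{|v|>R'}k\,|v|^2
\ \le\ C\Big(\frac1{\sqrt\Lambda}+\frac\kappa{(R')^\beta}\Big).
\]
\end{lemma}

\begin{proof}
We begin with a moment inequality of Povzner type \cite{Po}.
By~\eqref{eq:kin},
\[
|v'|\le|v|\cos\tfrac\th2+2|v_*|,\qquad
|v'_*|\le|v|\sin\tfrac\th2+2|v_*| .
\]
For $\ph=|v|^{5/2}$ and $|v_*|<|v|$ we therefore have
\[
A_\ph\le\gamma\,|v|^{5/2}+C|v_*||v|^{3/2},\qquad
\gamma=\av{\cos^{5/2}\tfrac\th2+\sin^{5/2}\tfrac\th2}<1 .
\]
Insert this into~\eqref{eq:mom}. By $k\le P$ and the last inequality
in~\eqref{eq:chi}, the term containing $|v_*|$ contributes at most
\[
Cj\iint f_n(v_*)\,|v_*|\,dv_*\,dx\int_{|v|>1}|v|^{-d-1/2}\,dv\le Cj .
\]
Since $\iint k_0|v|^{5/2}\le\delta V^{1/2}$, we find for $t\le\tau$ that
\begin{equation}\label{eq:povz}
\iint k(t)\,|v|^{5/2}+(1-\gamma)\int_0^t\!\iint\nu\,k\,|v|^{5/2}
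\ \le\ \delta V^{1/2}+C\Lambda .
\end{equation}
We now consider three ranges of velocities.

\smallskip
{\bf Case a)} $R'<|v|\le V/\Lambda$. Here the barrier is enough.
By~\eqref{eq:Phi} and~\eqref{eq:P}, the energy of $k$ in this range is
at most
\[
j\omega\int_{R'}^{V/\Lambda}\frac{dr}{r\,\Phi(r)}
\le j\omega\Big(\frac1{\beta(R')^\beta}+\frac1{\Lambda\kappa}\Big)
=2\delta\Big(\frac\kappa{\beta(R')^\beta}+\frac1\Lambda\Big).
\]

\smallskip
{\bf Case b)} $|v|\ge\Lambda V$. By~\eqref{eq:povz}, the energy of $k$
in this range is at most
$(\Lambda V)^{-1/2}(\delta V^{1/2}+C\Lambda)$. This tends to
$\delta\Lambda^{-1/2}$ as $n\to\infty$.

\smallskip
{\bf Case c)} $V/\Lambda<|v|<\Lambda V$. Let
\[
s_n(x,t)=\int_{|v_*|\le V/(2\Lambda)}F_*\,dv_* .
\]
For $n$ large we have $V/(2\Lambda)\ge\kappa^{1/\beta}$, so that
$\nu\ge\kappa s_n$ in the present range. Then~\eqref{eq:povz} gives
\begin{equation}\label{eq:sn}
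\limsup_{n\to\infty}\int_0^\tau\!\iint_{V/\Lambda<|v|<\Lambda V}
s_n\,k\,|v|^2\ \le\ \frac{\delta\sqrt\Lambda}{(1-\gamma)\kappa}
\ \le\ \frac{C\tau}{\sqrt\Lambda}.
\end{equation}
It remains to replace $s_n$ by the constant $m$. This is possible
because these particles cross the torus many times between collisions.

First, by~\eqref{eq:apriori}, for every $K\ge2$,
\[
0\le\int(\rho_n-s_n)\,dx\le\frac{CK}n+\frac C{\log K}
+\frac{C\Lambda^2}{V^2}.
\]
Together with Theorem~\ref{known}(ii) this shows that $s_n\to\rho$ in
$L^1(\T^d\times(0,\tau))$. The limit satisfies $\int\rho\,dx=m$ for all
$t$.

Next, set $u_n(x,\xi,t)=V^{d+2}k(x,V\xi,t)$ for $\xi$ in the shell
$\Omega=\{1/\Lambda<|\xi|<\Lambda\}$. On this shell
$V^{d+2}P(V\xi)\le j\Lambda^{d+2}/\kappa$, so $u_n$ is bounded
uniformly in $n$. Both $G[k]$ and $\nu k$ lie between $0$ and $\nu P$,
and $\int\nu\,dx\le Cn^\beta$. By~\eqref{eq:k}, therefore,
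\[
\big\|(\partial_t+V\xi\cdot\nabla_x)u_n
\big\|_{L^1(\T^d\times\Omega\times(0,\tau))}=O(n^\beta)=o(V).
\]
Lemma~\ref{lem:aver} of Appendix~C now allows us to replace $s_n$ by
$m>0$ in~\eqref{eq:sn}. Adding the three cases completes the proof.
\end{proof}

The last estimate concerns the energy that was present in $g$. It uses
only the ``loss'' term.

\begin{lemma}\label{lem:slow}
For $N>0$, $t\ge0$ and $n$ large,
\[
\iint_{|v|\le R}f_n(t)\,|v|^2\ \ge\
\iint_{|v|\le R}\min\{g,N\}\,|v|^2-CNR^{d+4}\,t .
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:fn} and the inequality $e^{-y}\ge1-y$,
\[
f_n(x+tv,v,t)\ge\min\{g(x,v),N\}-N\int_0^t\nu(x+sv,v,s)\,ds .
\]
For $|v|\le R$ we have
$\int\nu\,dx\le\iint f_n(v_*)(1+|v-v_*|^2)\,dv_*\,dx\le CR^2$.
Multiply by $|v|^2$ and integrate.
\end{proof}

\section{Construction of the solutions}\label{sec:con}

\begin{proof}[Proof of Theorem~\ref{local}]
Given $\Lambda$, $R$ and $\tau$, let $f$ be the limit of the sequence
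$f_n$ of Section~\ref{sec:cp}. By Theorem~\ref{known} it is a solution
of level $\cE$ with initial datum $g$. Since $k\le f_n$ and $k$
vanishes for $|v|\le R$, we have for $R'\ge R$
\[
\iint_{|v|\le R'}f_n\,|v|^2\ \ge\ \iint_{|v|\le R}f_n\,|v|^2+E(k)
-\iint_{|v|>R'}k\,|v|^2 .
\]
We average this over $(0,\tau)$ and apply Lemmas~\ref{lem:keep},
\ref{lem:down} and~\ref{lem:slow}. The left-hand side converges as
$n\to\infty$, since $|v|^2$ is bounded on $\{|v|\le R'\}$. Letting
$R'\to\infty$ afterwards, we obtain
\[
\begin{split}
\frac1\tau\int_0^\tau E(f(t))\,dt\ \ge\ &\delta
+\iint_{|v|\le R}\min\{g,N\}\,|v|^2\\
&-C\Big(\frac1{\sqrt\Lambda}+\frac\Lambda R+\frac\Lambda{\log K}
+(R^2K+NR^{d+4})\,\tau\Big).
\end{split}
\]
The constant $C$ does not depend on $\Lambda$, $R$, $K$, $N$ or $\tau$.

We choose the parameters in the following order. First take $\Lambda$
so that $C\Lambda^{-1/2}\le\eta/4$. Then take $R$, $K$ and $N$ so large
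that $C\Lambda(1/R+1/\log K)\le\eta/4$ and the integral on the right is
at least $E(g)-\eta/4$. Finally take $\tau$ so small that
$C(R^2K+NR^{d+4})\tau\le\eta/4$. The right-hand side is then at least
$\delta+E(g)-\eta=\cE-\eta$.
\end{proof}

The length $\tau$ depends on $g$, and we have no lower bound for it
along a solution. We therefore join the local solutions by a maximality
argument. No limit of solutions is taken at this stage, so no further
energy can be lost.

\begin{proof}[Proof of Theorem~\ref{thm:1}]
We treat any level $\cE\ge E(f_0)$; the theorem is the case
$\cE=E(f_0)$. Let $\mathcal S$ be the set of solutions of level $\cE$
with datum $f_0$, defined on some $[0,T]$ with $0\le T<\infty$ or on
$[0,T)$ with $T=\infty$, which satisfy
\begin{equation}\label{eq:budget}
\int_0^T\big(\cE-E(f(t))\big)\,dt\le\eps\,(1-e^{-T}).
\end{equation}
This set contains the trivial solution with $T=0$. We order it by
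extension.

If a chain in $\mathcal S$ has no largest element, its union is a
solution on some interval $[0,T)$. This solution
satisfies~\eqref{eq:budget} by monotone convergence. If $T<\infty$, it
extends to $[0,T]$ by Lemma~\ref{lem:cont} of Appendix~B. Thus every
chain has an upper bound, and by Zorn's lemma $\mathcal S$ has a
maximal element $f$.

Suppose that its interval is $[0,T]$ with $T<\infty$. The function
$g=f(T)$ is admissible and $E(g)\le\cE$. Apply Theorem~\ref{local} with
$\eta=\eps e^{-T-1}$, and append the resulting solution to $f$. By
Lemma~\ref{lem:cont} we get a solution of level $\cE$ on $[0,T+\tau]$.
Since $\tau\le1$, the left-hand side of~\eqref{eq:budget} increases by
at most
\[
\eps\,\tau\,e^{-T-1}\le\eps\,(e^{-T}-e^{-T-\tau}).
\]
So the extension belongs to $\mathcal S$, which contradicts maximality.

Hence $T=\infty$ and $\int_0^\infty(\cE-E(f(t)))\,dt\le\eps$. By
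Definition~\ref{def:sol}(c), this integral is also the total mass of
$\tr\mu$ on $\T^d\times(0,\infty)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Theorem~\ref{thm:1}, the infimum of
$\int_0^\infty(E(f_0)-E(f(t)))\,dt$ over the global DiPerna--Lions
solutions is zero. If there are finitely many of them, it is attained.
For a minimizer we have $\tr\mu=0$, hence $\mu=0$. This proves (i).

The existence statement in (ii) was obtained in the preceding proof.
For these solutions $T^{-1}\int_0^TE(f(t))\,dt\to\cE$ as $T\to\infty$,
so different levels give different solutions.
\end{proof}

\begin{remark}
The condition $\beta>0$ enters in Case a) of Lemma~\ref{lem:down}: it
says that the power law $|v|^{-d-2-\beta}$ has finite energy at
infinity. The finite volume of the torus is needed for a reservoir
independent of $x$ to have finite energy. The argument does not cover
Maxwell molecules, soft potentials or the whole space.
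\end{remark}

\appendix

\section*{Appendix A: Consequences of the entropy bound}

Let $f\ge0$ have bounded mass and energy, and let $H(f)$ be bounded
above. Distinguishing the cases $f\ge e^{-|v|^2}$ and $f<e^{-|v|^2}$,
we see that
\[
f\,(\log f)_-\le f|v|^2+2e^{-|v|^2/2}.
\]
Hence $\iint f|\log f|$ is bounded, and such functions form an
equi-integrable family.

For fixed $x$, the relative entropy of $f$ with respect to
$\rho\,\pi^{-d/2}e^{-|v|^2}$ is nonnegative. This means that
\[
\rho\log\rho\le\int f\log f\,dv+\int f|v|^2\,dv+\frac d2\,\rho\log\pi .
\]
Since $\rho\log\rho\ge-1$, integration in $x$ gives, for $K\ge2$,
\[
\log K\int_{\{\rho>K\}}\rho\,dx\le1+H(f)+E(f)+\frac d2\log\pi\iint f .
\]
This is the second bound in~\eqref{eq:apriori}.

\section*{Appendix B: Continuation of solutions in time}

\begin{lemma}\label{lem:cont}
{\rm(i)} A solution of level $\cE$ on $[0,T)$, $T<\infty$, extends to a
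solution of level $\cE$ on $[0,T]$. At every time it is admissible and
has the mass of $f_0$.

{\rm(ii)} A solution of level $\cE$ on $[0,T]$, followed by a solution
of level $\cE$ with initial datum $f(T)$, is a solution of level $\cE$.
\end{lemma}

\begin{proof}
The mass is constant by Definition~\ref{def:sol}(c). Fix $r>0$ and let
$U=\T^d\times\{|v|\le r\}$. We have
\[
\frac{Q^-(f)}{1+f}\le\int f_*\,(1+|v-v_*|^2)\,dv_* ,
\]
and the right-hand side is integrable on $U\times(0,T)$. Integrating
the equation in (a) over $U\times(0,t)$ and using $\log(1+f)\le f$, we
see that $Q^+(f)/(1+f)$ is integrable on $U\times(0,T)$ as well.

Consequently $\log(1+f(x+tv,v,t))$ has a limit in $L^1(U)$ as
$t\uparrow T$, and so $f(x+tv,v,t)$ converges in measure on $U$. By (b)
and Appendix~A these functions are equi-integrable and have uniformly
small tails in $v$. Thus they converge in $L^1(\T^d\times\R^d)$, and so
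does $f(t)$. The inequalities (b) hold at $t=T$ by lower
semicontinuity, and admissibility follows from Appendix~A. This proves
(i).

For (ii), note that $\log(1+f)$, $\rho$ and $\int fv\,dv$ are
continuous in time with values in $L^1$; for the last one we use the
bound on the energy. As we have just seen, the right-hand side in (a)
is locally integrable up to the time $T$ from both sides. The equations
in (a) and (c) therefore hold across $t=T$. The entropy inequality is
obtained by adding those of the two pieces.
\end{proof}

\section*{Appendix C: Averaging along fast trajectories}

\begin{lemma}\label{lem:aver}
Let $\Omega\subset\R^d$ be open and bounded, and let $V_n\to\infty$.
Assume that $u_n$ is bounded in
$L^\infty(\T^d\times\Omega\times(0,\tau))$ and that
\[
V_n^{-1}(\partial_t+V_n\,\xi\cdot\nabla_x)u_n\to0\quad\text{in }L^1 .
\]
Assume also that $s_n\to\rho$ in $L^1(\T^d\times(0,\tau))$, where
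$\int\rho\,dx=m$ for a.\,a. $t$. Then
\[
\int_0^\tau\!\iint(s_n-m)\,u_n\,|\xi|^2\,d\xi\,dx\,dt\to0 .
\]
\end{lemma}

\begin{proof}
Every subsequence has a further subsequence along which $u_n$ converges
weakly-$*$ to some $u$. This limit satisfies $\xi\cdot\nabla_xu=0$ in
the sense of distributions. Its Fourier coefficients in $x$ thus
satisfy $(\xi\cdot\ell)\,\hat u(\ell,\xi,t)=0$ for
$\ell\in\mathbb Z^d$. For $\ell\ne0$ we have $\xi\cdot\ell\ne0$ for
a.\,a. $\xi$, so $u$ does not depend on $x$. Since $s_n$ converges
strongly, the integrals tend to
$\int_0^\tau\!\iint(\rho-m)\,u\,|\xi|^2=0$.
\end{proof}

\end{document}
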